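\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\haus}{\mathcal H}
\newcommand{\nn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\comp}{\subset\subset}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[2]{\par\vspace{5pt}\noindent\underline{\it Step~#1.} \emph{#2}\par\noindent}
\newcommand{\collar}[3]{\begin{scope}[shift={#1}]
\fill[even odd rule,black!10] (90:#2)--(210:#2)--(330:#2)--cycle (90:#3)--(210:#3)--(330:#3)--cycle;
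\draw[line width=1pt] (90:#2)--(210:#2)--(330:#2)--cycle;
\draw (90:#3)--(210:#3)--(330:#3)--cycle;
\foreach \a/\b in {90/210,210/330,330/90} \draw (\a:#2)--(\a:#3)--(\b:#2);
\end{scope}}

\title[Singular set of anisotropic minimizing partitions]{On the singular set of minimizing partitions with anisotropic surface tensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study minimizing partitions when every pair of phases has its own anisotropic surface tension. In the plane, minimizers are known to be locally finite networks if the tensions are isotropic, or if all the interfaces carry the same smooth anisotropy. We show that this fails in general, even under a very strong ellipticity assumption. For every $d\in(0,1)$ we construct an energy for $29$ phases, defined by a positive definite quadratic form with constant coefficients, and a strict minimizer whose singular set has Hausdorff dimension $d$. In $\R^n$ we obtain every dimension between $n-2$ and $n-1$, so the singular set need not have codimension two. In the plane the result is optimal, since we prove that the dimension is always less than $1$. We also prove that planar minimizers are locally finite networks whenever the tensions are multiples of a single ${\rm C}^1$, strictly convex norm and satisfy the strict triangle inequality.
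\end{abstract}

\maketitle

\section{Introduction}

In a system of immiscible fluids, the cost of an interface depends on the two phases that it separates. In a polycrystal it also depends on the direction of the interface, in a way which changes from one pair of grains to another. The corresponding variational theory goes back to Almgren~\cite{Alm} and to Ambrosio and Braides~\cite{AB}. A \emph{partition} of an open set $\Omega\subseteq\R^n$ into $N$ phases is a function $u\in BV_{\rm loc}(\Omega;\{e_1,\dots,e_N\})$, where $e_1,\dots,e_N$ is the standard basis of $\R^N$. We write $E_i=\{u=e_i\}$ and $\Sigma_{ij}=\Omega\cap\partial^*E_i\cap\partial^*E_j$, and we call $\nu_{ij}$ the unit normal to $\Sigma_{ij}$ pointing from $E_i$ to $E_j$ (see~\cite{AFP} for sets of finite perimeter). Given norms $f_{ij}=f_{ji}$ on $\R^n$, called \emph{surface tensions}, the energy of $u$ in $A\subseteq\Omega$ is
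\begin{equation}\label{energy}
\F(u;A)=\sum_{i<j}\int_{A\cap\Sigma_{ij}}f_{ij}(\nu_{ij})\,d\haus^{n-1}\,.
\end{equation}

For isotropic tensions $f_{ij}(\nu)=\sigma_{ij}|\nu|$, the regularity theory rests on the monotonicity formula. Under the strict triangle inequality, planar minimizers consist of locally finitely many arcs, see~\cite{Whi,Mor,Leo}. For equal weights in $\R^3$, the singular set is made of curves by Taylor's theorem~\cite{Tay}. In the anisotropic case the monotonicity formula is lost~\cite{All}, and much less is known. Almgren~\cite{Alm} proved regularity almost everywhere for a class of weighted problems. For two phases and a smooth elliptic tension, the singular set has codimension at least three~\cite{SSA}. Planar clusters in which all the interfaces carry the same norm were studied by Morgan, French and Greenleaf~\cite{MFG}. Franceschi, Pratelli and Stefani~\cite{FPS} proved the Steiner property (locally finitely many arcs, meeting in triple points) for one anisotropic density, possibly non-symmetric and depending on the point. In place of the monotonicity formula they use circles which cross the boundary in few points, and a first order analysis of the junctions.

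The question that we address is whether this picture survives when the tension depends on the pair of phases. Are planar minimizers locally finite networks? More generally, does the singular set have codimension two? In works on anisotropic networks such as~\cite{BNR,BK} the finiteness of the network is part of the setting, and to our knowledge neither a proof nor a counterexample was available. We show that both answers are negative, and we determine how large the singular set can be in the plane. The statements need three definitions.

\begin{defn}[Minimal partitions and singular points]
A partition $u$ is \emph{minimal} if $\F(u;A)\le\F(v;A)$ whenever $A$ is open and $\{u\ne v\}\comp A\comp\Omega$. It is \emph{strictly minimal} if, in addition, equality holds only for $v=u$. A point of $\Omega$ is \emph{regular} if, in a neighborhood of it, $u$ is constant or takes two values separated by a ${\rm C}^1$ hypersurface. The other points form the relatively closed set $\Sing(u)$.
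\end{defn}

\begin{defn}[Strictly calibrable tensions]\label{defsc}
The tensions are \emph{strictly calibrable} if, for every $i\ne j$ and every unit vector $\nu$, there are $W_1,\dots,W_N\in\R^n$ such that
\begin{equation}\label{adm}
(W_l-W_k)\cdot\mu\le f_{kl}(\mu)\qquad\text{for all $k\ne l$ and all unit vectors $\mu$},
\end{equation}
with equality exactly when $(k,l,\mu)$ is $(i,j,\nu)$ or $(j,i,-\nu)$.
\end{defn}

\begin{defn}[Hilbertian and proportional tensions]
The tensions are \emph{Hilbertian} if there is a positive definite quadratic form $Q$ on $\R^{N\times n}$ such that
\[
f_{ij}(\nu)^2=Q\big((e_j-e_i)\otimes\nu\big)\,.
\]
They are \emph{proportional} if $f_{ij}=\sigma_{ij}\varphi$, where $\varphi$ is a norm with ${\rm C}^1$ and strictly convex unit ball, and the weights $\sigma_{ij}=\sigma_{ji}>0$ satisfy $\sigma_{ij}<\sigma_{ik}+\sigma_{kj}$ for all distinct $i,j,k$.
\end{defn}

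Both classes are strictly calibrable, see Section~\ref{meaning}. In the Hilbertian case $\F$ is simply the total variation of $u$, computed with a Euclidean norm on matrices. In particular, every tension is analytic and uniformly elliptic, and every Wulff shape is an ellipsoid. Our main result is the following.

\begin{mainthm}[Fractal singular sets]\label{A}
Let $n\ge2$ and $n-2<d<n-1$. There exist Hilbertian tensions for $N=29$ phases in $\R^n$, and a strictly minimal partition $u$ of a convex open set, such that $\Sing(u)$ has Hausdorff dimension $d$.
\end{mainthm}

In the plane, the minimizer is made of infinitely many triangles, which accumulate on a Cantor set. Since it is strictly minimal, the singularities cannot be avoided by choosing another minimizer with the same boundary values. Fractal singular sets are also known for area minimizing currents in suitably chosen Riemannian metrics~\cite{Liu}. Here, instead, the energy is translation invariant.

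Our second result shows that the value $1$ cannot be reached in the plane, and that the phenomenon requires different anisotropies, not just different weights.

\begin{mainthm}[Regularity in the plane]\label{B}
Let $n=2$, let the tensions be strictly calibrable, and let $u$ be a minimal partition of $\Omega$. There are constants $\gamma,\,C>0$, depending only on the tensions, for which the following holds.
\begin{enumerate}[(i)]
\item The Hausdorff dimension of $\Sing(u)$ is at most $1-\gamma$.
\item If the tensions are proportional and $B(x,3R)\subseteq\Omega$, then $B(x,R)$ contains at most $C$ singular points. Moreover, the interfaces form a locally finite union of segments.
\end{enumerate}
\end{mainthm}

For partitions without area constraints, part~(ii) extends both the isotropic case with weights and the anisotropic case without weights. The two theorems are proved in Section~\ref{proofs}. In Section~\ref{final} we show that fractal singular sets also occur for clusters of prescribed areas, and that blow-ups need not be cones.

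\subsection{Meaning of the ellipticity assumption}\label{meaning}

Definition~\ref{defsc} is a strict form of joint convexity, so it makes $\F$ lower semicontinuous~\cite[Theorem~5.22]{AFP}. It also excludes the degenerate situations in which one would expect counterexamples. Indeed, it implies that the unit ball of each $f_{ij}$ is strictly convex. Writing $W_j-W_i=(W_j-W_k)+(W_k-W_i)$, it gives $f_{ij}(\nu)<f_{ik}(\nu)+f_{kj}(\nu)$ for distinct $i,j,k$. Finally, by Lemma~\ref{calib} below, it makes every flat interface between two phases strictly minimal.

Hilbertian tensions are strictly calibrable by the Cauchy--Schwarz inequality for $Q$. In fact, $(e_l-e_k)\otimes\mu$ is a positive multiple of $(e_j-e_i)\otimes\nu$ only in the two cases listed in the definition. For proportional tensions, put $\sigma_{kk}=0$ and
\[
W_k=t_k\nabla\varphi(\nu)\,,\qquad t_k=\frac{\sigma_{ik}-\sigma_{jk}}2\,.
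\]
Then $t_j-t_i=\sigma_{ij}$, while $|t_l-t_k|<\sigma_{kl}$ for every other pair by the strict triangle inequality. It remains to recall that $\nabla\varphi(\nu)\cdot\mu\le\varphi(\mu)$ for every unit vector $\mu$, with equality only for $\mu=\nu$.

\subsection{Scheme of the proof}

In~\cite[Section~3.2]{FPS}, the first order condition at a junction is read backwards: given directions become an equilibrium if one prescribes suitable points and tangent lines of the unit ball of the density. The proof of Theorem~\ref{A} is similar in that the tensions are chosen to fit a given configuration, here an infinite triangulation. Minimality then follows from a paired calibration, in the sense of Lawlor and Morgan~\cite{LM} and Brakke~\cite{Bra}.

Only finitely many phases are available, so we take a self-similar triangulation and color it periodically. The obstruction to the existence of a calibration is a choice of lengths for the interfaces which closes up around every phase. The directions of the sides of a triangle determine their lengths up to a factor, a fact familiar from the theory of parallel redrawings~\cite{Wh}. Hence such lengths must be proportional to the actual ones, and this is incompatible with the change of scale (Lemma~\ref{rigid}). The form $Q$ is then found by linear algebra (Proposition~\ref{tensions}). The same rigidity gives strict minimality (Proposition~\ref{unique}).

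For Theorem~\ref{B} we follow the strategy of~\cite[Section~2]{FPS}: we look for circles with few crossings, and we straighten the partition inside them. This shows that the singular set is porous within the interfaces. The passage from porosity to dimension is a standard one, used for instance by David~\cite{Dav} for the Mumford--Shah functional. In the proportional case we count the singular points with the determinant of the stress tensor. Its sign comes from the monotone turning of the normal to the unit ball, which is also behind the $90^\circ$ property of~\cite{FPS}. Determinants of divergence-free tensors were used to estimate the nodes of a graph by Serre~\cite{Ser}, and in the study of anisotropic varifolds by De Philippis and Pigati~\cite{DP}.

\section{Proof of the main results}\label{proofs}

After collecting a few tools, we build the planar example in Sections~\ref{sec:tri}--\ref{sec:uni}. Sections~\ref{sec:por} and~\ref{sec:fin}, which do not depend on the example, contain the regularity theory. The proofs of the two theorems are completed in Section~\ref{sec:end}.

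\subsection{Some definitions and technical tools}

We write $\Lambda_{ij}(\nu)=(e_j-e_i)\otimes\nu$ for the matrix whose $j$-th row is $\nu$, whose $i$-th row is $-\nu$, and whose other rows vanish. For every partition,
\begin{equation}\label{Du}
Du=\sum_{i<j}\Lambda_{ij}(\nu_{ij})\,\haus^{n-1}\res\Sigma_{ij}\,,\qquad
D\one_{E_i}=-\sum_{j\ne i}\nu_{ij}\,\haus^{n-1}\res\Sigma_{ij}\,.
\end{equation}
We identify a family $W=(W_1,\dots,W_N)$ with the linear functional $W(\Lambda)=\sum_iW_i\cdot\Lambda_i$, where $\Lambda_i$ is the $i$-th row of $\Lambda$. We say that $W$ is \emph{admissible} if~\eqref{adm} holds. An admissible $W$ \emph{calibrates} $u$ if $W(\Lambda_{ij}(\nu_{ij}))=f_{ij}(\nu_{ij})$ almost everywhere on each $\Sigma_{ij}$.

\begin{lem}[Paired calibrations]\label{calib}
If $W$ calibrates $u$, then $u$ is minimal. Moreover, $W$ calibrates every competitor with the same energy.
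\end{lem}
\begin{proof}
If $\{u\ne v\}\comp A\comp\Omega$, then $Dv(A)=Du(A)$. Hence~\eqref{Du} gives
\[
\F(v;A)\ge W(Dv(A))=W(Du(A))=\F(u;A)\,,
\]
with equality only if $W$ calibrates $v$.
\end{proof}

Let now $n=2$. We call $J$ the union of the interfaces, and $\Gamma$ the support of $|Du|$ in $\Omega$. By the slicing theory of $BV$ functions~\cite[Section~3.11]{AFP} and the coarea formula, almost every radius $t$ is \emph{good} for a given center $x$. This means that the two traces of $u$ on $\partial B(x,t)$ coincide and have a finite number $m(t)$ of jumps. Moreover,
\begin{equation}\label{slice}
\int_0^Rm(t)\,dt\le\haus^1(J\cap B(x,R))\,.
\end{equation}
We will also use the following classical fact, see~\cite[Section~1.1]{Pom}.

\begin{thm}[Janiszewski]\label{jan}
If two closed subsets of the $2$-sphere have connected complements, and their intersection is connected or empty, then their union has connected complement.
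\end{thm}

\subsection{A self-similar triangulation}\label{sec:tri}

Fix $0<r<1/2$. Let $\Delta$ be a closed equilateral triangle, and let $\Omega$ be its interior. Since $r<1/2$, there are two homotheties $S_1,S_2$ of ratio $r$ which map $\Delta$ onto disjoint subsets of $\Omega$. We set
\[
P=\Delta\setminus\big(S_1(\Omega)\cup S_2(\Omega)\big)\,.
\]
Along each of the three components of $\partial P$ we take a \emph{collar}, namely the part of $P$ between that component and a nearby concentric, homothetic triangle. We take the collars so thin that they are pairwise disjoint, see Figure~\ref{fig}.

Let $y_1,y_2,y_3$ be the vertices of a component of $\partial P$, and $y_1',y_2',y_3'$ the corresponding vertices of the nearby triangle. We cut the collar into the six triangles $y_my_{m+1}y_m'$ and $y_{m+1}y'_{m+1}y'_m$, with indices modulo $3$. The rest of $P$ is a polygon with two holes and nine vertices. We triangulate it without adding vertices, which takes $11$ triangles by Euler's formula. Altogether, $P$ is divided into closed triangles $T_1,\dots,T_{29}$.

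\begin{figure}[htbp]
\centering
\begin{tikzpicture}[scale=.62]
\collar{(0,0)}{5.77}{4.9}
\collar{(-1.8,-1.15)}{1.3}{1.8}
\collar{(1.8,-1.15)}{1.3}{1.8}
\draw (-1.8,-1.4) node {\tiny $S_1(\Omega)$};
\draw (1.8,-1.4) node {\tiny $S_2(\Omega)$};
\end{tikzpicture}
\caption{The set $P$ and its three collars. The $11$ triangles between the collars are not drawn.}\label{fig}
\end{figure}

For a finite, possibly empty word $w$ in the letters $1,2$, let $S_w$ be the corresponding composition of homotheties. The triangles $S_w(T_i)$ will be called \emph{tiles}. They form a locally finite triangulation of $\Delta\setminus K$, where $K=S_1(K)\cup S_2(K)$ is a Cantor set of Hausdorff dimension $\log2/\log(1/r)$, see~\cite{Hut}. We define
\begin{equation}\label{defu}
u=e_i\qquad\text{on }\ \bigcup\nolimits_wS_w(T_i)\,.
\end{equation}
The sum of the perimeters of the tiles is a multiple of $\sum_k(2r)^k$, so it is finite. Hence $u\in BV(\Omega)$, and the interfaces of $u$ are, up to negligible sets, the sides of the tiles not lying on $\partial\Omega$.

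Let us list these interfaces. For a side $s$ of $\Delta$, we call $a_s$, $b_s^1$ and $b_s^2$ the indices of the triangles having $s$, $S_1(s)$ and $S_2(s)$ as a side. These nine indices are distinct. A \emph{contact} is an unordered pair of one of the following two kinds:
\begin{itemize}
\item a pair $\{i,j\}$ such that $T_i$ and $T_j$ share a side;
\item a pair $\{a_s,b_s^1\}$ or $\{a_s,b_s^2\}$.
\end{itemize}
Since the collars are disjoint, no pair is of both kinds, and $\{b_s^1,b_s^2\}$ is not a contact. A contact $\{i,j\}$ is \emph{carried} by one side of $T_i$ and one side of $T_j$. These are the common side for the first kind, and the sides $s$ and $S_1(s)$, or $s$ and $S_2(s)$, for the second. Each side $s$ of $\Delta$ carries two contacts, and every other side carries one.

We call $\C$ the set of the contacts. For $\omega=\{i,j\}\in\C$, we call $\nn_{ij}$ the outer normal of $T_i$ on the side carrying $\omega$. Then $\nn_{ji}=-\nn_{ij}$, so the matrix
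\[
\lambda_\omega=\Lambda_{ij}(\nn_{ij})
\]
does not depend on the order of $i$ and $j$. By construction, two phases $i,j$ of $u$ have a common interface exactly when $\{i,j\}\in\C$, and its normal is $\nn_{ij}$.

Next, we group the vertices of the triangles $T_i$ into \emph{nodes}. A vertex not lying on $\partial P$ is a node by itself, and for each corner $y$ of $\Delta$ the set $\{y,S_1(y),S_2(y)\}$ is a node. The \emph{star} $\St(p)$ of a node $p$ is the set of the indices $i$ such that $T_i$ has a vertex in $p$. A contact is a \emph{spoke} of $p$ if the sides carrying it have an endpoint in $p$. A triangle which meets a component of $\partial P$ lies in the corresponding collar, and meets $\partial P$ in one vertex or one side. This gives the following two facts.
\begin{enumerate}[(F1)]
\item The vertices of each $T_i$ belong to three different nodes.
\item Let $p,q$ be the nodes of the endpoints of a side. If the side is not in $\partial P$, then $\St(p)\cap\St(q)$ consists of the indices of the two triangles which share it. If the side is $s$, $S_1(s)$ or $S_2(s)$, then $\St(p)\cap\St(q)=\{a_s,b_s^1,b_s^2\}$. In both cases, the third nodes of these triangles are different from each other.
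\end{enumerate}
In particular, $i$ is the only index lying in the stars of all three nodes of $T_i$. Moreover, a contact is a spoke of $p$ if and only if both its indices lie in $\St(p)$.

We say that a vector $x\in\R^\C$ is \emph{balanced at $i$} if the $i$-th row of $\sum_\omega x_\omega\lambda_\omega$ vanishes, that is, if $\sum_jx_{\{i,j\}}\nn_{ij}=0$. Up to a factor, the only linear relation between the outer normals of a triangle has the lengths of the sides as coefficients. Therefore, $x$ is balanced at $i$ if and only if there is $c_i\in\R$ such that
\begin{equation}\label{ci}
\sum_{\omega\text{ carried by }\ell}x_\omega=c_i\,\haus^1(\ell)\qquad\text{for every side $\ell$ of $T_i$}\,.
\end{equation}

\begin{lem}[Rigidity]\label{rigid}
Let $x\in\R^\C$.
\begin{enumerate}[(i)]
\item If $p$ is a node and $x$ is balanced at every $i\notin\St(p)$, then $x_\omega=0$ for every contact $\omega$ which is not a spoke of $p$.
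\item If $k\ne l$ and $x$ is balanced at every $i\notin\{k,l\}$, then $x_\omega=0$ for every contact $\omega\ne\{k,l\}$, with one exception. If $\{k,l\}=\{b_s^1,b_s^2\}$, then $x$ may take opposite non-zero values on $\{a_s,b_s^1\}$ and $\{a_s,b_s^2\}$.
\end{enumerate}
\end{lem}
\begin{proof}
We divide the proof into four steps.

\step{I}{The change of scale.}
Let $x$ be balanced outside a set of indices $Z$. Assume that any two triangles with indices outside $Z$ are joined by a chain of such triangles, in which consecutive ones share a side. Assume also that, for some $s$, none of $a_s,b_s^1,b_s^2$ is in $Z$. We claim that $c_i=0$ for every $i\notin Z$.

By~\eqref{ci}, two triangles with indices outside $Z$ which share a side have the same constant. Hence $c_i=c$ does not depend on $i\notin Z$. The balance at $b_s^1$ and at $b_s^2$ shows that both the contacts carried by $s$ have weight $cr\haus^1(s)$. The balance at $a_s$ then gives $c=2rc$, so $c=0$.

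\step{II}{Step~I applies if $Z=\St(p)$, or if $Z=\{k,l\}$ and $T_k\cap T_l=\emptyset$.}
Let $D$ be the complement of the interior of $P$ in the sphere $\R^2\cup\{\infty\}$. In both cases, $\bigcup_{i\in Z}T_i$ is a disjoint union of closed topological discs, each of which meets $D$ in a connected or empty set. This is clear for two disjoint triangles. If $p$ is a vertex $y'_m$, there is one disc, and it meets $D$ in the side $y_my_{m+1}$. If $p$ comes from a corner of $\Delta$, there is one disc in each collar, and it meets $D$ in two consecutive sides.

We add these discs to $D$ one at a time. By Theorem~\ref{jan}, the open set which remains is connected. A generic path in it avoids the vertices, and provides the required chain.

It remains to find $s$. If $Z=\{k,l\}$, or if $p$ is a vertex $y'_m$, then $Z$ contains at most two of the nine indices $a_s,b_s^1,b_s^2$, so one of the three sides works. If $p$ comes from a corner, we take the side opposite to that corner.

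\step{III}{Proof of~(i).}
We know that $c_i=0$ for $i\notin\St(p)$. If $\omega$ is not a spoke, then it has an index $i\notin\St(p)$, and~\eqref{ci} gives $x_\omega=0$ unless the relevant side of $T_i$ carries two contacts. Thus the only case left is, up to exchanging the holes, $\omega=\{a_s,b_s^1\}$ with $a_s\notin\St(p)$ and $b_s^1\in\St(p)$. Here $p$ is the third node of $T_{b_s^1}$, so $b_s^2\notin\St(p)$ by~(F2). Then $x$ vanishes on $\{a_s,b_s^2\}$, and the balance at $a_s$ gives $x_\omega=0$.

\step{IV}{Proof of~(ii).}
We first show that $c_i=0$ for every $i\notin\{k,l\}$. If $T_k\cap T_l=\emptyset$, this follows from Steps~I and~II. Otherwise $k,l\in\St(p)$ for some node $p$, and~(i) applies. By~(F1) every triangle has a side with no endpoint in $p$, and~\eqref{ci} for this side gives $c_i=0$.

Now let $\omega\ne\{k,l\}$. As in Step~III, $x_\omega=0$ unless, up to exchanging the holes, $\omega=\{a_s,b_s^1\}$ with $a_s\notin\{k,l\}$ and $b_s^1\in\{k,l\}$. In this case $x$ takes opposite values on the two contacts carried by $s$, and these values vanish unless $b_s^2\in\{k,l\}$ too.
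\end{proof}

\subsection{The choice of the surface tensions}

\begin{prop}\label{tensions}
There are Hilbertian tensions and an admissible family $V$ such that, for $k\ne l$ and $|\nu|=1$,
\begin{equation}\label{equality}
V(\Lambda_{kl}(\nu))=f_{kl}(\nu)\qquad\Longleftrightarrow\qquad\{k,l\}\in\C\ \text{ and }\ \nu=\nn_{kl}\,.
\end{equation}
In particular, $V$ calibrates the partition $u$ defined in~\eqref{defu}.
\end{prop}
\begin{proof}
The matrices $\lambda_\omega$ are linearly independent. Indeed, if $\sum x_\omega\lambda_\omega=0$, then Lemma~\ref{rigid}(i) applies to every node, and each contact fails to be a spoke of some node. We call $L$ their span, and we choose a linear functional $V$ on $\R^{29\times2}$ with $V(\lambda_\omega)=1$ for every $\omega\in\C$.

For $k\ne l$, consider the plane $\Pi_{kl}=\{\Lambda_{kl}(\nu):\nu\in\R^2\}$. If $\sum x_\omega\lambda_\omega\in\Pi_{kl}$, then $x$ is balanced outside $\{k,l\}$. Hence Lemma~\ref{rigid}(ii) gives
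\begin{equation}\label{inter}
\Pi_\omega\cap L=\R\lambda_\omega\quad\text{if }\omega\in\C\,,\qquad\qquad V=0\ \text{ on }\ \Pi_{kl}\cap L\quad\text{if }\{k,l\}\notin\C\,.
\end{equation}
By the first property and the linear independence, $\Pi_\omega$ meets the span of the $\lambda_{\omega'}$ with $\omega'\ne\omega$ only at $0$. So there is a linear functional $\xi_\omega$ such that
\[
\xi_\omega=V\ \text{ on }\Pi_\omega\,,\qquad\qquad\xi_\omega(\lambda_{\omega'})=0\ \text{ for every }\omega'\ne\omega\,.
\]
By the second property, there is $M>0$ such that $|V|\le M\dist(\cdot,L)$ on every plane $\Pi_{kl}$ with $\{k,l\}\notin\C$. Here the distance is the Euclidean one. We define
\[
Q(\Lambda)=\sum_{\omega\in\C}\xi_\omega(\Lambda)^2+4M^2\dist(\Lambda,L)^2\,.
\]
This quadratic form is positive definite, because on $L$ the $\xi_\omega$ are the coordinates in the basis $(\lambda_\omega)$. We let $f_{kl}$ be the corresponding tensions.

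If $\{k,l\}\notin\C$, then $V\le\sqrt Q/2$ on $\Pi_{kl}$. If $\omega\in\C$, then $Q\ge V^2+4M^2\dist(\cdot,L)^2$ on $\Pi_\omega$, and $Q(\lambda_\omega)=V(\lambda_\omega)=1$. Thus $V\le\sqrt Q$ on $\Pi_\omega$, and by~\eqref{inter} equality holds exactly on the non-negative multiples of $\lambda_\omega$. This proves that $V$ is admissible and satisfies~\eqref{equality}.
\end{proof}

\subsection{Uniqueness of the minimizer}\label{sec:uni}

\begin{prop}\label{unique}
With the tensions of Proposition~\ref{tensions}, the partition $u$ is strictly minimal.
\end{prop}
\begin{proof}
By Lemma~\ref{calib}, $u$ is minimal. Let $v$ be a competitor with the same energy, and denote its phases by $E_k$. Then $V$ calibrates $v$. By~\eqref{equality}, all the interfaces of $v$ correspond to contacts and have the normals $\nn_{kl}$. We call $\mu_\omega$ the length measure on the interface of $v$ corresponding to $\omega$. We will repeatedly use that, for every Lipschitz function $\chi$,
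\begin{equation}\label{product}
D(\chi\one_{E_k})=\one_{E_k}\nabla\chi\,dx-\sum_{l:\,\{k,l\}\in\C}\nn_{kl}\,\chi\,\mu_{\{k,l\}}\,.
\end{equation}
If $\chi\one_{E_k}$ has zero trace on $\partial\Omega$, then this measure has integral zero over $\Omega$.

\step{I}{A Lipschitz function $\psi_p$ for every node $p$.}
For $i\notin\St(p)$ we set $g_i^p=0$. For $i\in\St(p)$, let $y$ be the vertex of $T_i$ in $p$. Consider the affine function which vanishes on the side opposite to $y$, and whose value at $y$ is $r$ if $y\in S_1(\partial\Omega)\cup S_2(\partial\Omega)$ and $1$ otherwise. We call $g_i^p$ its gradient.

For every contact $\{i,j\}$, the vectors $g_i^p$ and $g_j^p$ have the same component along the sides which carry it. Indeed, both components vanish if the contact is not a spoke. For a spoke of the first kind the two affine functions agree on the common side, and for a spoke of the second kind both slopes are $1/\haus^1(s)$.

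Hence $g_j^p-g_i^p$ is parallel to $\nn_{ij}$, and the field $\sum_ig_i^p\one_{E_i}$ is curl-free in $\Omega$. It is then the gradient of a Lipschitz function $\psi_p$. Recall that $v=u$ near $\partial\Omega$. We fix the additive constant so that, near $\partial\Omega$, $\psi_p$ is the function which is affine on each triangle of the outer collar, equals $1$ at the vertices in $p$, and equals $0$ at the other vertices. In particular, $\psi_p\ge0$ on $\partial\Omega$, and $\psi_p=0$ on the side $s$ if $a_s\notin\St(p)$.

\step{II}{If $k\notin\St(p)$, then $\psi_p=0$ almost everywhere in $E_k$.}
Let $\chi=|\psi_p|$ and $x_\omega=\int\chi\,d\mu_\omega$. For $k\notin\St(p)$ we have $\nabla\chi=0$ almost everywhere in $E_k$, and $\chi\one_{E_k}$ has zero trace on $\partial\Omega$. Integrating~\eqref{product}, we find that $x$ is balanced at $k$. Lemma~\ref{rigid}(i) then gives
\begin{equation}\label{nonspoke}
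\psi_p=0\quad\text{$\mu_\omega$-almost everywhere, whenever $\omega$ is not a spoke of $p$}\,.
\end{equation}
No contact containing $k$ is a spoke, so the measure~\eqref{product} vanishes. Thus $\chi\one_{E_k}$ is constant, and the constant is $0$.

\step{III}{The function $\psi_p$ is non-negative.}
Let $k\in\St(p)$, and integrate~\eqref{product} with $\chi=\max\{-\psi_p,0\}$. We get
\[
\big|E_k\cap\{\psi_p<0\}\big|\,g_k^p+\sum_l\nn_{kl}\int\chi\,d\mu_{\{k,l\}}=0\,,
\]
and by~\eqref{nonspoke} only the spokes of $p$ contribute to the sum. Consider the vector from the barycenter of $T_k$ to its vertex in $p$. It has a positive scalar product with $g_k^p$, and also with the outer normals of the two sides through that vertex. Therefore $|E_k\cap\{\psi_p<0\}|=0$. Together with Step~II, this proves the claim.

\step{IV}{Conclusion.}
The previous steps apply in particular to $u$, and we call $\bar\psi_p$ the resulting functions. Let $T$ be a tile of phase $k$, and let $p$ be one of the three nodes of $T_k$. By~\eqref{nonspoke}, or by the normalization for a side on $\partial\Omega$, the affine function $\bar\psi_p|_T$ vanishes on the side opposite to $p$. It is then positive on the rest of $T$.

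We call $T$ \emph{fixed} if $\psi_p=\bar\psi_p$ on $T$ for all the nodes $p$. For this it is enough that the equalities hold at one interior point. Indeed, near such a point the functions $\psi_p$ of the three nodes of $T_k$ are positive. By Step~II and~(F2), $v=e_k$ there, so the gradients agree and the equalities persist. Thus the set of the interior points where they hold is open and closed in the interior of $T$. This also shows that $v=u$ on every fixed tile. The three triangles $T_{a_s}$ are fixed, because $\psi_p=\bar\psi_p$ near $\partial\Omega$.

Let now $T\subseteq S_w(P)$ be a fixed tile of phase $k$. Let $T'$ be a tile of phase $k'$ which shares a side with $T$ and lies in $S_w(\Delta)$. We claim that $T'$ is fixed. Call $p,q$ the nodes of the common side, and $\nn$ its normal pointing to $T'$. In a small disc $B$ centered at the midpoint of the side, $\psi_p$ and $\psi_q$ are positive. So only phases in $\St(p)\cap\St(q)$ occur in $B$.

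Let $i\ne k'$ be one of these phases. By~(F2), either $i=k$, or $k'=a_s$ and $\{i,k\}=\{b_s^1,b_s^2\}$. In both cases, if $p'$ is the third node of $T_i$, then $g_i^{p'}$ is a negative multiple of $\nn$, while $g_j^{p'}=0$ for the other phases $j$ occurring in $B$. Hence $\psi_{p'}$ is non-increasing in the direction $\nn$ inside $B$. On the common side we have $\psi_{p'}=\bar\psi_{p'}=0$. By Step~III, $\psi_{p'}$ vanishes in $B\cap T'$, so $|E_i\cap B\cap T'|=0$.

It follows that $v=e_{k'}=u$ in $B\cap T'$. All the functions $\psi_p$ and $\bar\psi_p$ then agree there, and $T'$ is fixed. Every tile can be reached from the triangles $T_{a_s}$ by such moves, so $v=u$ almost everywhere.
\end{proof}

\subsection{Porosity of the singular set}\label{sec:por}

In this section and in the next one, $n=2$, the tensions are any strictly calibrable ones, and $u$ is any minimal partition. All the constants depend only on the tensions, unless otherwise stated. We say that a partition is \emph{flat} in a disc if it is constant there, or if it takes two values separated by a chord. We write $B_t=B(0,t)$.

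\begin{lem}[At most two crossings]\label{two}
Let $B=B(x,t)\comp\Omega$, where $t$ is a good radius. If $m(t)=0$, then $u$ is constant in $B$. If $m(t)=2$, then $u$ is flat in $B$.
\end{lem}
\begin{proof}
Let $v$ be equal to $u$ outside $B$, and flat in $B$ with the same trace. By minimality, $\F(u;B)\le\F(v;B)$, and this settles the case $m(t)=0$. If $m(t)=2$, let the chord separate the phases $i$ and $j$ with normal $\nu$, and take $W$ as in Definition~\ref{defsc}. Then
\[
\F(u;B)\ge W(Du(B))=W(Dv(B))=\F(v;B)\,,
\]
so equality holds. Hence the only interface of $u$ in $B$ is $\Sigma_{ij}$, with normal $\nu$. Thus $u$ is a function of $x\cdot\nu$ in $B$, and its trace shows that $u=v$.
\end{proof}

\begin{lem}[Length in a disc]\label{density}
There is a constant $C_0$ such that, whenever $B(x,R)\subseteq\Omega$, one has $\haus^1(J\cap B(x,R))\le C_0R$. If $x\in\Gamma$, then also $\haus^1(J\cap B(x,R))\ge2R$.
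\end{lem}
\begin{proof}
For the upper bound, we replace $u$ by a constant in $B(x,t)$ and let $t\nearrow R$ through good radii. If $x\in\Gamma$, Lemma~\ref{two} excludes $m(t)=0$, and $m(t)=1$ is impossible on a circle. The lower bound then follows from~\eqref{slice}.
\end{proof}

We call \emph{model} a partition of the plane which is constant, or which takes two values separated by a line through the origin.

\begin{lem}[Almost flat implies flat]\label{flat}
For every model $w$ there is $\eps(w)>0$ with the following property. If $u$ is minimal in $B_1$ and $\|u-w\|_{L^1(B_1)}<\eps(w)$, then $u$ is flat in $B_{1/2}$. If $w$ is constant, then $u$ is constant in $B_{1/2}$.
\end{lem}
\begin{proof}
It suffices to show that any sequence of minimal partitions $u_h\to w$ in $L^1(B_1)$ has a subsequence which satisfies the conclusion. We call $J_h$ and $m_h$ the corresponding interfaces and numbers of jumps. Up to a subsequence, there is $t\in(3/4,1)$ which is good for all the $u_h$ and such that the traces on $\partial B_t$ converge in $L^1$. Replacing $u_h$ by $w$ in $B_t$, we get
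\begin{equation}\label{upper}
\F(u_h;B_t)\le\F(w;B_t)+o(1)\,.
\end{equation}
If $w$ is constant, then~\eqref{slice} gives, for large $h$, a good radius $\rho\in(1/2,3/4)$ with $m_h(\rho)=0$. We conclude by Lemma~\ref{two}.

Otherwise, let $w$ have phases $i,j$ and normal $\nu$, and take $W$ as in Definition~\ref{defsc}. By the convergence of the traces, $W(Du_h(B_t))=\F(w;B_t)+o(1)$. Together with~\eqref{upper}, this gives
\[
\F(u_h;B_t)-W(Du_h(B_t))\to0\,.
\]
Fix $\eta>0$. Since the equality cases in~\eqref{adm} are only the two prescribed ones, outside a set of length $o(1)$ the interfaces of $u_h$ in $B_t$ are of type $\Sigma_{ij}$ with $|\nu_{ij}-\nu|<\eta$. As $\eta$ is arbitrary and $\F(w;B_t)=2tf_{ij}(\nu)$, from~\eqref{upper} and~\eqref{slice} we obtain
\[
\int_0^tm_h(\rho)\,d\rho\le\haus^1(J_h\cap B_t)\le2t+o(1)\,.
\]
On the other hand, $u_h\to w$ implies that $m_h(\rho)\ge2$ outside a set of radii of measure $o(1)$. So, for large $h$, there is a good radius $\rho\in(1/2,3/4)$ with $m_h(\rho)=2$, and Lemma~\ref{two} applies again.
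\end{proof}

In particular, near a regular point the interface is a segment.

\begin{lem}[Porosity]\label{porous}
There is $\delta\in(0,1)$ such that every disc $B(x,R)\subseteq\Omega$ with $x\in\Gamma$ contains a disc $B(y,\delta R)$ with $y\in\Gamma$ and with no singular points.
\end{lem}
\begin{proof}
Otherwise, after rescaling, there are minimal partitions $u_h$ of $B_1$, with $0\in\Gamma_h$, for which the claim fails in $B_1$ with $\delta=1/h$. By Lemma~\ref{density}, up to a subsequence they converge in $L^1(B_1)$ to a partition $u_\infty$. This partition is not constant, by Lemma~\ref{flat}. Hence it has a jump point $z\in B_1$, at which its rescalings converge to a non-constant model $w$.

Let $\eps\le\eps(w)$ be so small that no partition $\eps$-close to $w$ in $L^1(B_1)$ is constant in $B_{1/4}$. Fix $\rho<1-|z|$ such that $u_\infty(z+\rho\,\cdot)$ is at distance less than $\eps$ from $w$. The same is true for $u_h(z+\rho\,\cdot)$ if $h$ is large. Then $u_h$ is flat in $B(z,\rho/2)$, and there is $y\in\Gamma_h\cap B(z,\rho/4)$. The disc $B(y,\rho/4)$ gives a contradiction as soon as $1/h<\rho/4$.
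\end{proof}

\subsection{Finitely many junctions}\label{sec:fin}

We now assume that $f_{ij}=\sigma_{ij}\varphi$ are proportional tensions. We call $\tau$ a unit tangent vector to $J$, and we set $\sigma=\sigma_{ij}$ on $\Sigma_{ij}$. We also write $\phi(\tau)=\varphi(\tau^\perp)$, where $\perp$ is the rotation by $90^\circ$, so that the energy is $\int_J\sigma\phi(\tau)\,d\haus^1$. For unit vectors $\tau,\tau'$, let
\[
\kappa(\tau,\tau')=\big(\nabla\phi(\tau)\wedge\nabla\phi(\tau')\big)\,(\tau\wedge\tau')\,,
\]
where $\wedge$ is the determinant. This function is continuous, and even in each variable. Moreover,
\begin{equation}\label{sign}
\kappa(\tau,\tau')>0\qquad\text{unless }\tau'=\pm\tau\,.
\end{equation}
Indeed, when $\tau'$ turns from $\tau$ to $-\tau$, the outer normal to the unit ball of $\phi$ turns strictly monotonically, in the same sense, by exactly $180^\circ$.

\begin{lem}[Tilt at a singular point]\label{tilt}
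There is $c>0$ such that, if $x\in\Sing(u)$ and $B=B(x,\eps)\subseteq\Omega$, then
\[
\int_{J\cap B}\int_{J\cap B}\kappa\big(\tau(y),\tau(y')\big)\,d\haus^1(y)\,d\haus^1(y')\ge c\,\eps^2\,.
\]
\end{lem}
\begin{proof}
Otherwise there are minimal partitions $u_h$ of $B_1$, singular at $0$, for which the double integral tends to $0$. By Lemma~\ref{density}, $2\le\haus^1(J_h)\le C_0$. So there are unit vectors $\tau_h$ with $\int_{J_h}\kappa(\tau,\tau_h)\,d\haus^1\to0$. Up to a subsequence, $\tau_h\to\tau_\infty$ and $u_h\to u_\infty$ in $L^1(B_1)$. By~\eqref{sign} and the continuity of $\kappa$, we get $\int_{J_h}|\tau\wedge\tau_\infty|\,d\haus^1\to0$.

This means that the derivative of $u_h$ in the direction $\tau_\infty$ tends to $0$ in total variation. Hence $u_\infty$ is a $BV$ function of one variable with finitely many values, and it coincides with a model in some disc $B_\rho$. By Lemma~\ref{flat}, $u_h$ is flat near $0$ for large $h$, which is a contradiction.
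\end{proof}

\begin{prop}\label{count}
If $B(x,3R)\subseteq\Omega$, then $B(x,R)$ contains at most $C$ singular points.
\end{prop}
\begin{proof}
We may assume that $x=0$. Let $X$ be a smooth vector field with compact support. Deforming $u$ by the map $y\mapsto y+tX(y)$ turns its energy into $\int_J\sigma\phi(\tau+t\nabla X\,\tau)\,d\haus^1$. Differentiating at $t=0$, we find that the rows of the matrix-valued measure
\[
\mathcal T=\sigma\,\nabla\phi(\tau)\otimes\tau\ \haus^1\res J
\]
are divergence-free. Fix a non-negative mollifier $\zeta$, supported in $B_3$ and positive on $\overline{B_2}$. For $\eps<R/3$ set $\mathcal T_\eps=\mathcal T*\zeta_\eps$ in $B_{2R}$. By the Cauchy--Binet formula,
\[
\det\mathcal T_\eps(z)=\frac12\int_J\int_J\sigma(y)\sigma(y')\,\kappa\big(\tau(y),\tau(y')\big)\,\zeta_\eps(z-y)\,\zeta_\eps(z-y')\,d\haus^1(y)\,d\haus^1(y')\,.
\]
Thus $\det\mathcal T_\eps\ge0$. Moreover, by Lemma~\ref{tilt} there is a constant $c'>0$ such that
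\begin{equation}\label{lower}
\int_{B(z,\eps)}\det\mathcal T_\eps\ge c'\qquad\text{for every }z\in\Sing(u)\cap B_R\,.
\end{equation}

Since the rows of $\mathcal T_\eps$ are divergence-free, they are the rotated gradients of the components of a smooth map $Y:B_{2R}\to\R^2$. In particular, $\det\nabla Y=\det\mathcal T_\eps$ and $|\nabla Y|=|\mathcal T_\eps|$. By Lemma~\ref{density} and Fubini's theorem, there is $t\in(R,2R)$ such that $\int_{\partial B_t}|\nabla Y|\le C_1$, where $C_1$ depends only on the tensions. Adding a constant to $Y$, we may assume that $|Y|\le C_1$ on $\partial B_t$. Then
\begin{equation}\label{jac}
\int_{B_t}\det\mathcal T_\eps=\frac12\oint_{\partial B_t}Y\wedge dY\le\frac{C_1^2}2\,.
\end{equation}
Given finitely many singular points in $B_R$, we take $\eps$ so small that the discs of radius $\eps$ around them are disjoint and contained in $B_R$. By~\eqref{lower} and~\eqref{jac}, their number is at most $C_1^2/(2c')$.
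\end{proof}

\subsection{Conclusion}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{A}]
Let first $n=2$, and take $r=2^{-1/d}\in(0,1/2)$, so that $K$ has dimension $d$. The partition~\eqref{defu} is strictly minimal for the Hilbertian tensions of Proposition~\ref{tensions}, by Proposition~\ref{unique}. Every vertex of a tile which lies in $\Omega$ is singular, since at least three interfaces issue from it. The points of $K$ are limits of such vertices, so they are singular too. All the other points are regular. Since the vertices are countably many, $\Sing(u)$ has dimension $d$.

For $n\ge3$, take the planar example of dimension $d-(n-2)$, and set $\tilde u(x',x'')=u(x')$ in $\Omega\times\R^{n-2}$. Split the matrices accordingly as $\Lambda=(\Lambda',\Lambda'')$, and define
\[
\widetilde Q(\Lambda)=Q(\Lambda')+|\Lambda''|^2\,,\qquad\widetilde V(\Lambda)=V(\Lambda')\,.
\]
Then $\widetilde V$ is admissible and calibrates $\tilde u$. Any partition that it calibrates has all its normals in $\R^2\times\{0\}$, so it does not depend on $x''$. By Lemma~\ref{calib}, $\tilde u$ is strictly minimal. Its singular set is $\Sing(u)\times\R^{n-2}$, which has dimension $d$.
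\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $S$ be a compact subset of $\Sing(u)$. For small $t>0$, set
\[
G(t)=\haus^1\big(J\cap\{\dist(\cdot,S)<t\}\big)\,.
\]
Take a maximal family of disjoint discs $B(x_1,t),\dots,B(x_q,t)$ centered on $S$. The discs $B(x_a,3t)$ cover $\{\dist(\cdot,S)<t\}$, so Lemma~\ref{density} gives
\[
2qt\le G(t)\le3C_0qt\,.
\]
By Lemma~\ref{porous}, each $B(x_a,t)$ contains a disc $B(y_a,\delta t)$ which is centered on $\Gamma$ and does not meet $S$. The concentric disc of radius $\delta t/2$ lies in $\{\delta t/2\le\dist(\cdot,S)<t\}$, and it contains a length at least $\delta t$ of $J$. Therefore
\[
G(\delta t/2)\le G(t)-q\delta t\le\Big(1-\frac\delta{3C_0}\Big)G(t)\,.
\]
Define $\gamma>0$ by $(\delta/2)^\gamma=1-\delta/(3C_0)$. By iteration $G(t)=O(t^\gamma)$, so $S$ is covered by $q=O(t^{\gamma-1})$ discs of radius $3t$. This proves~(i).

The first assertion of~(ii) is Proposition~\ref{count}. To prove the second one, let $x\in\Gamma$, and take a disc $B(x,\rho)\comp\Omega$ with no singular points except possibly $x$. In $B(x,\rho)\setminus\{x\}$ the set $\Gamma$ is locally a straight line. Hence its components are segments with endpoints in $\partial B(x,\rho)\cup\{x\}$. Those which meet $B(x,\rho/2)$ have length at least $\rho/2$, so they are finitely many by Lemma~\ref{density}.
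\end{proof}

\section{Final comments}\label{final}

\subsection{Clusters with prescribed areas}

The example does not depend on the presence of a boundary condition. Consider a planar cluster, that is, disjoint sets $E_1,\dots,E_{29}$ of finite area and perimeter, and call $E_0$ the complement of their union. To the energy~\eqref{energy} we add the terms $\int_{\Sigma_{i0}}f_{i0}(\nu_{i0})\,d\haus^1$, where
\[
f_{i0}(\nu)=\beta|\nu|-V_i\cdot\nu\,,\qquad\beta>\max\nolimits_i|V_i|\,.
\]
Here the inner tensions and the vectors $V_i$ are those of Proposition~\ref{tensions}. The outer tensions are positive, smooth and uniformly elliptic but, as is allowed in~\cite{FPS}, they need not be even.

\begin{prop}
For every $d\in(0,1)$ there are an energy of this form and a bounded cluster which minimizes it among all the clusters with the same areas, and whose singular set has Hausdorff dimension $d$.
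\end{prop}
\begin{proof}
For any cluster, the function $v=\sum_{i\ge1}e_i\one_{E_i}$ satisfies $V(Dv(\R^2))=0$. Subtracting this identity, we can write the energy as
\[
\beta\,\haus^1(\partial^*E_0)+\sum_{1\le i<j}\int_{\Sigma_{ij}}\big(f_{ij}(\nu_{ij})-(V_j-V_i)\cdot\nu_{ij}\big)\,d\haus^1\,.
\]
Take $r=2^{-1/d}$, and restrict the partition~\eqref{defu} to a disc $B\comp\Omega$ centered on $K$. This disc contains a set $S_w(\Delta)$, so all the phases have positive area and the singular set has dimension $d$. For this cluster the first term is minimal by the isoperimetric inequality. The second term, which is always non-negative, vanishes.
\end{proof}

\subsection{Blow-ups, and some remaining questions}

Let $u$ be the partition~\eqref{defu}, and let $z\in\Omega$ be the fixed point of $S_1$. Since $u\circ S_1=u$, the partition extends to the whole plane by self-similarity, and every blow-up of $u$ at $z$ is a dilation of this extension. Its phases have bounded components, so no blow-up at $z$ is a cone. Thus the absence of a monotonicity formula is a real feature of these energies, already in the plane.

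We do not know the least number of phases for which infinitely many junctions can occur, and we have not tried to optimize the number $29$. Theorem~\ref{B} is proved here only in the plane and without area constraints. In particular, our results do not decide whether the singular set has codimension two for proportional tensions in dimension $n\ge3$.

\end{document}
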